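# Uniform rectifiability and the $L^p$ Dirichlet problem for second order elliptic operators with complex coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^n$ be a uniform domain with Ahlfors regular boundary. Let $\mathcal L=\operatorname{div}A\nabla+b\cdot\nabla$ be an elliptic operator or system with complex coefficients satisfying a Carleson measure condition of arbitrary size. We prove that if the $L^p$ Dirichlet problem for $\mathcal L$ is solvable for one $p\in(1,\infty)$, then $\Omega$ is a chord-arc domain, so that its boundary is uniformly rectifiable. This extends a theorem of Hofmann, Martell, Mayboroda, Toro and Zhao for real scalar equations. We also prove that, for complex equations, the square function of solutions is controlled by their nontangential maximal function if and only if $\Omega$ is chord-arc. The proofs use no elliptic measure, no maximum principle and no De Giorgi–Nash–Moser estimates.

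## 1. Introduction

This paper shows that solvability of the $L^p$ Dirichlet problem forces the boundary to be uniformly rectifiable, for second order elliptic equations and systems with complex coefficients. The same method characterizes chord-arc domains by square function estimates.

Dindoš and Pipher [DP] solved the $L^p$ Dirichlet problem above a Lipschitz graph for complex $p$-elliptic operators, under a Carleson condition part of which must be small. They noted that this condition is suited to chord-arc domains. They also pointed to [HMT], where the geometry of the boundary is recovered from the elliptic measure of a real operator.

For real scalar operators this program has since been completed in uniform domains with Ahlfors regular boundary: under the Carleson condition, the Dirichlet problem is solvable in some $L^p$ exactly when the domain is chord-arc. Sufficiency comes from [DJ] and [KP]. Necessity was proved in [HMU] and [AHMNT] for the Laplacian, in [HMT] for a restricted class of coefficients, and in [HMMTZ] in general. There are parallel characterizations by Carleson measure estimates for bounded solutions [HMM1], [GMT], [AGMT]. These necessity proofs rely on positivity of the Green function and on the maximum principle, and we know of no version of them for general complex coefficients or systems.

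Let $n\ge2$, and let $\Omega\subset\mathbb R^n$ be open and either bounded or with unbounded boundary. Write $\delta(X)=\operatorname{dist}(X,\partial\Omega)$ and $\sigma=\mathcal H^{n-1}|_{\partial\Omega}$. We consider
$$\mathcal Lu=\partial_i(A_{ij}\partial_ju)+b_i\partial_iu,\qquad u:\Omega\to\mathbb C^m,$$
where $A_{ij}$ and $b_i$ are complex $m\times m$ matrices. Ellipticity means that, for all $v\in C_c^\infty(\Omega;\mathbb C^m)$,
$$|A|+\delta|b|\le\Lambda,\qquad \operatorname{Re}\int_\Omega\big(\langle A\nabla v,\nabla v\rangle-\langle b\cdot\nabla v,v\rangle\big)\ge\lambda\int_\Omega|\nabla v|^2. \tag{1.1}$$
The Carleson condition is that $A$ is locally Lipschitz and, for $x\in\partial\Omega$ and $r>0$,
$$\int_{B(x,r)\cap\Omega}\ \sup_{B(X,\delta(X)/2)}\big(|\nabla A|^2+|b|^2\big)\,\delta(X)\,dX\le\Lambda r^{n-1}. \tag{1.2}$$
No smallness is assumed. The geometric terms, the energy solution $u_f$ and the maximal function $\tilde N_a$ are defined in Section 2.

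**Theorem 1.1.** *Let $\Omega$ be a uniform domain with Ahlfors regular boundary, and let $\mathcal L$ satisfy (1.1) and (1.2). Suppose that for some $p\in(1,\infty)$, $a>0$ and $K<\infty$,*
$$\|\tilde N_a(u_f)\|_{L^p(\sigma)}\le K\|f\|_{L^p(\sigma)}\qquad\text{for all }f\in C_c^\infty(\mathbb R^n;\mathbb C^m). \tag{1.3}$$
*Then $\Omega$ is a chord-arc domain. In particular $\partial\Omega$ is uniformly rectifiable. The chord-arc constants depend only on $n,m,p,a,K,\lambda,\Lambda$ and the uniformity and Ahlfors constants.*

*Remark.* We assume neither $p$-ellipticity nor anything about the adjoint operator. Condition (1.2) enters only through Lemma 2.1, so the theorem holds for all measurable coefficients that satisfy the conclusion of that lemma. Some hypothesis of this kind is needed even for real equations [DM].

Our second result concerns the local square function estimate
$$\int_{B(x,r)\cap\Omega}|\nabla u|^2\delta\,dX\le K\int_{B(x,Kr)}\big(\tilde N_K^{Kr}u\big)^2d\sigma, \tag{1.4}$$
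required for all weak solutions $u$, all $x\in\partial\Omega$ and $0<r<\operatorname{diam}\partial\Omega$. On Lipschitz domains, estimates of this type were proved in [DKPV] for real symmetric systems with constant coefficients, and in [KP] for real equations. They were proved in [DP] and [DHM] for complex equations and systems with structural conditions on one row of $A$. The paper [HMM2] transfers such estimates to rougher domains. We need no structural condition.

**Theorem 1.2.** *If $\partial\Omega$ is uniformly rectifiable and $\mathcal L$ satisfies (1.1) and (1.2), then (1.4) holds for some $K$.*

**Theorem 1.3.** *Let $\Omega$ be a uniform domain with Ahlfors regular boundary, and let $\mathcal L$ satisfy (1.1) and (1.2). Assume that $m=1$, or more generally that $A_{ij}\xi_i\xi_j$ is a symmetric matrix for all $\xi\in\mathbb R^n$. Then the following are equivalent.*

(i) *$\Omega$ is a chord-arc domain.*

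(ii) *The estimate (1.4) holds for some $K$.*

*If $A$ is constant and $b=0$, they are also equivalent to*

(iii) *$\int_{B(x,r)\cap\Omega}|\nabla u|^2\delta\le Kr^{n-1}\|u\|_\infty^2$ for some $K$, all bounded solutions $u$, and all $x,r$ as in (1.4).*

The symmetry assumption holds for the systems of linear elasticity. Theorems 1.1 and 1.2 together give the following.

**Corollary 1.4.** *Under the hypotheses of Theorem 1.1, all solutions of $\mathcal Lu=0$ satisfy (1.4).*

Here is the idea of the necessity proofs. If $\Omega$ is not chord-arc, a blow-up gives a constant coefficient operator on the complement of a set $\Sigma$ that is nowhere flat. We then ask whether single layer potentials with vanishing moments can have a large integral over $\Sigma$.

- If they can at every scale, there are solutions that are negligible off $\Sigma$ but not on $\Sigma$.
- If they cannot, a second blow-up gives a Lipschitz solution whose gradient oscillates at every point and scale of $\Sigma$.

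Each alternative contradicts (1.3) and (1.4).

Several ingredients have precedents. Blow-up to constant coefficients is used in [HMMTZ]. Matching low order moments is Vitushkin's device [V]. The second alternative is related to reflectionless measures [JN] and to the square function criteria of [DS]. The construction in Section 7 is in the spirit of [KKPT], and the corona reduction in Section 6 follows [HMM1].

For the Laplacian, solvability implies uniform rectifiability without any connectivity assumption [HLMN]. Our necessity proofs do use uniformity, and we do not know whether it can be dropped. We claim no converse to Theorem 1.1.

## 2. Uniform domains, nontangential maximal functions and Carleson measures

### 2.1. Definitions

A measure $\nu$ with support $\Sigma$ is *Ahlfors regular* if $\nu(B(x,r))\approx r^{n-1}$ for $x\in\Sigma$ and $0<r<\operatorname{diam}\Sigma$. Then $\nu\approx\mathcal H^{n-1}|_\Sigma$. We call $\partial\Omega$ Ahlfors regular if $\sigma$ is. Covering arguments give, for such $x,r$,
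$$|\{X\in B(x,r):\operatorname{dist}(X,\Sigma)<\tau r\}|\le C\tau r^n, \tag{2.1}$$
and, for every $\varepsilon$-separated set $\{x_i\}\subset\Sigma$,
$$\sum_i\Big(1+\frac{|X-x_i|}{\varepsilon}\Big)^{-n}\le\frac{C\varepsilon}{\varepsilon+\operatorname{dist}(X,\{x_i\})}. \tag{2.2}$$
An *$\varepsilon$-partition* of $\Sigma$ is a maximal $\varepsilon$-separated set $\{x_i\}$ together with a Borel partition of $\Sigma$ into sets $Q_i\subset B(x_i,\varepsilon)$.

The domain $\Omega$ is *uniform* if any $X,Y\in\Omega$ are joined in $\Omega$ by a curve of length at most $C|X-Y|$ whose points $Z$ satisfy
$$\delta(Z)\ge C^{-1}\min(|Z-X|,|Z-Y|).$$
It is *chord-arc* if moreover $\partial\Omega$ is Ahlfors regular and each $B(x,r)$, with $x\in\partial\Omega$ and $r<\operatorname{diam}\partial\Omega$, contains a ball of radius $cr$ disjoint from $\Omega$. The boundary of a chord-arc domain is uniformly rectifiable [DJ].

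When $\partial\Omega$ is Ahlfors regular, Hardy's inequality $\|v/\delta\|_2\le C\|\nabla v\|_2$ holds on $C_c^\infty(\Omega)$ [L]. The completion $\dot W_0^{1,2}(\Omega)$ of $C_c^\infty(\Omega)$ in the gradient norm then consists of all $v$ with $\nabla v,\,v/\delta\in L^2(\Omega)$. If $\nabla f\in L^2(\mathbb R^n)$, the Lax–Milgram lemma gives a unique solution $u_f$ with $u_f-f\in\dot W_0^{1,2}(\Omega)$, and $\|\nabla u_f\|_2\le C\|\nabla f\|_2$.

Testing (1.1) with rapidly oscillating functions gives
$$\operatorname{Re}\langle A_{ij}\xi_i\xi_j\eta,\eta\rangle\ge\lambda|\xi|^2|\eta|^2,\qquad\xi\in\mathbb R^n,\ \eta\in\mathbb C^m. \tag{2.3}$$
For constant $A$, (2.3) implies Gårding's inequality on $\mathbb R^n$.

For $x\in\partial\Omega$ put
$$\tilde N_au(x)=\sup\Big\{\Big(\delta(X)^{-n}\int_{B(X,\delta(X)/2)}|u|^2\Big)^{1/2}:\ X\in\Omega,\ |X-x|<(1+a)\delta(X)\Big\}.$$
The truncated version $\tilde N_a^h$ uses only points with $\delta(X)<h$. Extending $u$ by zero, we also put
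$$\mathcal Mu(x)=\sup_{r>0}r^{-n}\int_{B(x,r)}|u|\,dX.$$
Fubini's theorem gives $\int_{B(x,r)}|u|\le Cr\int_{B(x,Cr)}\tilde N_au\,d\sigma$. By the Hardy–Littlewood theorem on $\partial\Omega$, (1.3) therefore implies
$$\|\mathcal Mu_f\|_{L^p(\sigma)}\le C\|f\|_{L^p(\sigma)}. \tag{2.4}$$
By truncation, mollification and Fatou's lemma, (2.4) extends to continuous $f$ with $\nabla f\in L^2$ and $f=O((1+|X|)^{1-n})$.

### 2.2. Balls on which the coefficients are nearly constant

**Lemma 2.1.** *Let $\Omega$ be uniform with Ahlfors regular boundary, $x\in\partial\Omega$ and $r<\operatorname{diam}\partial\Omega$. Suppose that $F$ is locally Lipschitz, $|\nabla F|\le g$, $|F|+\delta g\le M$, and*
$$\int_{B(x,r)\cap\Omega}\sup_{B(X,\delta(X)/2)}g^2\ \delta(X)\,dX\le Mr^{n-1}.$$
*For every $\varepsilon>0$ there are $y\in\partial\Omega\cap B(x,r/2)$, $s\in[c_\varepsilon r,r/4]$ and a constant $F_0$, $|F_0|\le M$, such that*
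$$\int_{B(y,s)\cap\Omega}\big(|F-F_0|+\delta g\big)\le\varepsilon s^n.$$
*Here $c_\varepsilon>0$ depends only on $\varepsilon$, $M$, $n$ and the constants of $\Omega$.*

*Proof.* Let $W_J(y,s)=\{X\in\Omega:|X-y|<Js,\ \delta(X)>s/J\}$. Call $(y,s)$ bad if the supremum of $\delta g$ on $W_J(y,s)$ exceeds $\tau$. In that case
$$\int_{W_{2J}(y,s)}\sup_{B(X,\delta(X)/2)}g^2\ \delta(X)^{2-n}dX\ge c\tau^2.$$
Integrate over $y\in B(x,r/2)$ and $s<r/(4J)$ against $d\sigma\,ds/s$. By Fubini's theorem, the bad pairs have measure at most $C(J,\tau,M)r^{n-1}$. Hence some pair with $s\ge c(J,\tau,M)r$ is not bad.

By uniformity, any two points of $B(y,s)\cap\Omega$ with $\delta>Cs/J$ are joined in $W_J(y,s)$ by a curve of length at most $Cs$. On this set of points, $F$ oscillates by at most $CJ\tau$ and $\delta g\le\tau$. The rest of $B(y,s)\cap\Omega$ has measure at most $Cs^n/J$, by (2.1). Choose $J$ large and then $\tau$ small. ∎

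## 3. Limit configurations and the estimates they inherit

Let $\mathcal A$ be the class of all pairs $(\Omega,\mathcal L)$ that satisfy, with one fixed set of constants, either the hypotheses of Theorem 1.1 (*case D*) or those of Theorem 1.3 together with (ii) or (iii) (*case S*). When (iii) is assumed, $\mathcal L$ is kept fixed. The class $\mathcal A$ is invariant under translations and dilations.

### 3.1. Geometry of the limit

**Definition 3.1.** A nonzero measure $\nu$ and a constant tensor $A^0$ form a *limit configuration* if there are $(\Omega_k,\mathcal L_k)\in\mathcal A$ such that $\operatorname{diam}\partial\Omega_k\to\infty$, $\sigma_k\to\nu$ weakly, and for every $R$,
$$|B(0,R)\setminus\Omega_k|+\int_{B(0,R)\cap\Omega_k}\big(|A^{(k)}-A^0|+\delta_k|b^{(k)}|\big)\to0.$$

Translates and normalized dilates of a limit configuration are limit configurations. By a diagonal argument, so are their nonzero weak limits.

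**Lemma 3.2.** *If no limit configuration exists, then the domains in $\mathcal A$ are chord-arc with uniform constants.*

*Proof.* Suppose they are not. Let $\varepsilon=1/k$, and take $c_\varepsilon$ from Lemma 2.1 with $F=A$ and $g=|\nabla A|+|b|$. Some pair in $\mathcal A$ has a boundary ball $B(x,r)$ containing no exterior ball of radius $\varepsilon c_\varepsilon r$. Let $B(y,s)$ be given by Lemma 2.1. Every point of $B(y,s)\setminus\Omega$ has $\delta<\varepsilon s$, so $|B(y,s)\setminus\Omega|\le C\varepsilon s^n$.

Translate and dilate so that $y=0$ and $s=\varepsilon^{-1/(2n)}$. Then $\varepsilon s^n\to0$ and $s\to\infty$, and a subsequence converges to a limit configuration. ∎

It remains to show that limit configurations do not exist. Fix one, and write $\Sigma=\operatorname{supp}\nu$, $\delta=\operatorname{dist}(\cdot,\Sigma)$ and $\mathcal L_0=\operatorname{div}A^0\nabla$. Constants may now depend on the configuration.

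The measure $\nu$ is Ahlfors regular, $\Sigma$ is unbounded, $\delta_k\to\delta$ locally uniformly, and $A^0$ satisfies (2.3). A ball whose closure misses $\Sigma$ eventually misses $\partial\Omega_k$. Since $|B(0,R)\setminus\Omega_k|\to0$, it then lies in $\Omega_k$. Taking limits of curves, we see that $\mathbb R^n\setminus\Sigma$ is a uniform domain.

**Lemma 3.3.** *For every ball $B=B(x,r)$ centered on $\Sigma$ and every affine function $\ell$,*
$$\sup_B|\ell|\le Cr^{1-n}\int_B|\ell|\,d\nu. \tag{3.1}$$
*Hence each linear functional on affine functions that is bounded by $\sup_B|\ell|$ has the form $\int h\ell\,d\nu$, with $h$ supported in $B$ and $|h|\le Cr^{1-n}$.*

*Proof.* If (3.1) fails, rescaling gives a limit configuration with $0\in\Sigma$ in which $\Sigma\cap B(0,1)$ lies in a hyperplane $\Pi$. Let $\mathbf n$ be its unit normal, let $x\in\Sigma\cap B(0,1/2)$, and let $s$ be small. The curve joining $x+s\mathbf n$ to $x-s\mathbf n$ crosses $\Pi$ at a point $Z$ with $|Z-x|\le Cs$ and $\delta(Z)\ge s/C$.

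Thus $\Sigma\cap B(0,1/2)$ has no point of density in $\Pi$. It is therefore $\mathcal H^{n-1}$-null, which contradicts Ahlfors regularity. The last assertion follows from the Hahn–Banach theorem. ∎

### 3.2. Potentials

The operator $\mathcal L_0$ has an even fundamental matrix $E$, smooth away from $0$, with $\nabla E$ homogeneous of degree $1-n$ [M, Chapter 11]. If $n\ge3$, $E$ is homogeneous of degree $2-n$. If $n=2$, it is a constant matrix times $\log|X|$ plus a term homogeneous of degree $0$. We have $E*\mathcal L_0v=v$ for compactly supported distributions $v$. In case S we have $E=E^T$.

By a *potential* we mean a function $z=E*(h\nu)$, where $h\in L^\infty(\nu;\mathbb C^m)$ has compact support and $\int h\,d\nu=0$. Potentials form a vector space. They are continuous on $\mathbb R^n$, solve $\mathcal L_0z=0$ off $\Sigma$, are $O((1+|X|)^{1-n})$, and have $\nabla z\in L^2$.

Suppose $h$ is supported in $B(x,r)$ with $x\in\Sigma$, and $|h|\le1/r$. Then $|z|\le C$. If also $\int h\ell\,d\nu=0$ for all affine $\ell$, we call $z$ a *molecule at $(x,r)$*. Taylor's formula gives, for molecules,
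$$|z(X)|\le C\Big(1+\frac{|X-x|}r\Big)^{-n},\qquad|\nabla z(X)|\le\frac Cr\log\Big(2+\frac r{\delta(X)}\Big)\Big(1+\frac{|X-x|}r\Big)^{-n}. \tag{3.2}$$

**Lemma 3.4.** *In a limit configuration with $0\in\Sigma$, every potential $z$ satisfies*
$$\|\mathcal Mz\|_{L^p(\nu)}\le C\|z\|_{L^p(\nu)}\qquad\text{in case D}, \tag{3.3}$$
$$\int_{B(0,2)}|\nabla z|^2\delta\le C\|z\|_\infty^2\qquad\text{in case S}. \tag{3.4}$$

*Proof.* Let $u_k$ be the energy solution in $\Omega_k$ with datum $z$. Extend $v_k=u_k-z$ by zero. Then $\|\nabla v_k\|_2+\|v_k/\delta_k\|_2\le C\|\nabla z\|_2$.

Any weak limit point $v$ has $\nabla v,\,v/\delta\in L^2$, so $v\in\dot W_0^{1,2}(\mathbb R^n\setminus\Sigma)$. Passing to the limit in the equation gives $\mathcal L_0(z+v)=0$ off $\Sigma$. Hence $\mathcal L_0v=0$ there, and $v=0$ by Gårding's inequality. By Rellich's theorem $v_k\to0$ in $L^2_{\rm loc}(\mathbb R^n)$. So $u_k1_{\Omega_k}\to z$ in $L^2_{\rm loc}$, and $1_{\Omega_k}\nabla u_k\to\nabla z$ weakly in $L^2$.

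In case D, apply (2.4) in $\Omega_k$. The decay of $z$ gives $\|z\|_{L^p(\sigma_k)}\to\|z\|_{L^p(\nu)}$. For each fixed $r$, the averages $r^{-n}\int_{B(x,r)}|u_k|$ converge to those of $z$ locally uniformly in $x$. This proves (3.3) with the supremum restricted to finitely many radii, and monotone convergence removes the restriction.

Suppose next that (ii) is assumed. For every fixed $R$, Fubini's theorem gives
$$\int_{B(0,R)}(\tilde N_K^Rv_k)^2d\sigma_k\le C\int_{B(0,CR)}\frac{|v_k|^2}{\delta_k}\le C\|v_k/\delta_k\|_2\|v_k\|_{L^2(B(0,CR))}\to0.$$
Apply (1.4) to $u_k=z+v_k$ on a boundary ball of radius $3$ containing $B(0,2)$. Weak lower semicontinuity gives (3.4).

Finally suppose that (iii) is assumed, and $z=E*(h\nu)$. Approximating $h$ by continuous functions, choose uniformly bounded $h_k$, supported in a fixed ball, with $\int h_k\,d\sigma_k=0$ and $h_k\sigma_k\to h\nu$ weakly. The solutions $E*(h_k\sigma_k)$ converge to $z$ uniformly on $\mathbb R^n$, and their gradients converge locally uniformly off $\Sigma$. Applying (iii) to them gives (3.4). ∎

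## 4. Integrals of molecules and Lipschitz solutions

Fix a smooth $\chi$ that vanishes on $B(0,1)$ and equals $1$ outside $B(0,2)$. Define the matrix function
$$W(X)=\int\Big[E(X-y)-\chi(y)\big(E(-y)+X\cdot(\nabla E)(-y)\big)\Big]d\nu(y).$$
The integral converges because $|\nabla^2E(y)|\le C|y|^{-n}$. The function $W$ is continuous and $\mathcal L_0W=\nu I$. Splitting the integral at $|y-x|=2r$ shows that
$$\inf_{\ell\text{ affine}}\ \sup_{B(x,r)}|W-\ell|\le Cr,\qquad x\in\Sigma,\ r>0. \tag{4.1}$$

If $z=E*(h\nu)$ is a molecule, then Fubini's theorem, the moment conditions and the evenness of $E$ give $\int z\,d\nu=\int Wh\,d\nu$. For a unit vector $e\in\mathbb C^m$ put
$$d_e(x,r)=r^{-n}\inf_{\ell\text{ affine}}\int_{B(x,r)}|W^Te-\ell|\,d\nu.$$
By $L^1$–$L^\infty$ duality,
$$r^{n-1}d_e(x,r)=\max\Big\{\Big|e\cdot\int z\,d\nu\Big|:\ z\text{ a molecule at }(x,r)\Big\}. \tag{4.2}$$
In particular these numbers are invariant under rescaling of the configuration.

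**Lemma 4.1.** *Assume either that $\inf_{x,r}\max_ed_e(x,r)=0$, or that $E=E^T$ and $\inf_{x,r,e}d_e(x,r)=0$. Then there are a limit configuration $(\nu',A^0)$ with $0\in\operatorname{supp}\nu'$, a unit vector $e$, and a Lipschitz function $U$ on $\mathbb R^n$ such that $\mathcal L_0U=e\nu'$.*

*Proof.* Consider the second assumption, with $d_{e_k}(x_k,r_k)\to0$ and $e_k\to e$. Choose $\tau_k\to0$ so slowly that $\tau_k^{-n}d_{e_k}(x_k,r_k)\to0$. Rescale $B(x_k,\tau_kr_k)$ to the unit ball. Along a subsequence the rescaled measures $\nu_k$ converge to a limit configuration $\nu'$, with support $\Sigma'$. The corresponding functions $W_k$ converge locally uniformly to $W'$.

Since $d_e(x,s)\le(r/s)^nd_e(x,r)$ for $s<r$, the numbers $d_{e_k}(0,R)$ of $\nu_k$ tend to $0$ for every $R$. By (3.1) the minimizing affine functions stay bounded. So $W'^Te$ agrees with an affine function $\ell$ on $\Sigma'\cap B(0,R)$, and by (3.1) again $\ell$ does not depend on $R$. Thus $U=W'e-\ell$ vanishes on $\Sigma'$, and $\mathcal L_0U=e\nu'$.

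Under the first assumption, the same argument shows that every entry of $W'$ is affine on $\Sigma'$. We then define $U$ in the same way, with any $e$.

On a ball $B(x,r)$ centered on $\Sigma'$, (4.1) gives an affine $\ell'$ with $|U-\ell'|\le Cr$. Then $|\ell'|\le Cr$ on $\Sigma'\cap B(x,r)$, and hence on $B(x,r)$ by (3.1). Therefore $|U|\le C\operatorname{dist}(\cdot,\Sigma')$. Interior estimates now show that $U$ is Lipschitz. ∎

**Lemma 4.2.** *Suppose that $0\in\Sigma$, $U$ is Lipschitz, and $\mathcal L_0U=e\nu$ with $|e|=1$.*

(a) *There is $c>0$ such that $r^{-n}\int_{B(x,r)}|\nabla U-F_0|\ge c$ for all $x\in\Sigma$, $r>0$ and constants $F_0$.*

(b) *For each $j$ there are a function $w$, with $w-\partial_jU$ smooth in $B(0,3)$, and potentials $z_\varepsilon$, such that $|z_\varepsilon|\le C(1+|X|)^{1-n}$ and $z_\varepsilon\to w$ locally uniformly off $\Sigma$ as $\varepsilon\to0$.*

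*Proof.* For (a), test $\operatorname{div}A^0(\nabla U-F_0)=e\nu$ against a bump function adapted to $B(x,r)$.

For (b), take $\psi\in C_c^\infty(B(0,4))$ equal to $1$ on $B(0,3)$, and put $w=\partial_jE*(\psi e\nu)$. We have $\mathcal L_0(\psi U)=\psi e\nu+g$, where $g$ is bounded, compactly supported and zero on $B(0,3)$. Hence
$$w=\partial_j(\psi U)-\partial_jE*g.$$
So $w$ is bounded and $w-\partial_jU$ is smooth in $B(0,3)$.

Take an $\varepsilon$-partition and put $m_i=\int_{Q_i}\psi\,d\nu$. By Lemma 3.3 there is $h_i$, supported in $B(x_i,\varepsilon)$, such that
$$|h_i|\le C/\varepsilon,\qquad\int h_i\ell\,d\nu=-m_i\,\partial_j\ell\quad\text{for all affine }\ell.$$
We take $h_i=0$ if $m_i=0$. Let $z_i=E*(h_ie\nu)$ and $z_\varepsilon=\sum z_i$. Then $|z_i|\le C$. For $|X-x_i|\ge2\varepsilon$, both $z_i(X)$ and $\partial_jE*(1_{Q_i}\psi e\nu)(X)$ equal
$$m_i\,\partial_jE(X-x_i)e+O\big(\varepsilon^n|X-x_i|^{-n}\big). \tag{4.3}$$
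By (2.2), $|z_\varepsilon-w|\le C\varepsilon/\delta$ wherever $\delta\ge2\varepsilon$.

If $\delta(X)<2\varepsilon$, use (2.1) to choose $X'$ with $|X-X'|\le C\varepsilon$ and $\delta(X')\ge2\varepsilon$. By (4.3) and the bound $|z_i|\le C$,
$$|z_i(X)-z_i(X')|\le C(1+|X-x_i|/\varepsilon)^{-n}.$$
Summing, $|z_\varepsilon(X)|\le|z_\varepsilon(X')|+C\le C$. The decay at infinity follows from (4.3), since $\sum|m_i|\le C$. ∎

## 5. The $L^p$ Dirichlet problem

We are in case D. The next lemma takes the place of Fatou's theorem.

**Lemma 5.1.** *In a limit configuration with $0\in\Sigma$, let $z_k$ be potentials with $|z_k|\le C(1+|X|)^{1-n}$. Suppose that $z_k\to w$ pointwise off $\Sigma$ and $z_k|_\Sigma\to f$ weakly in $L^p(\nu)$. Then*
$$\lim_{r\to0}r^{-n}\int_{B(x,r)}|w-f(x)|\,dX=0\qquad\text{for }\nu\text{-a.e. }x.$$

*Proof.* By Mazur's lemma there are convex combinations $y_k$ of $\{z_l:l\ge k\}$ that converge to $f$ in $L^p(\nu)$. They also converge to $w$ in $L^1_{\rm loc}(\mathbb R^n)$. Apply (3.3) to $y_l-y_k$ and let $l\to\infty$. Fatou's lemma gives
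$$\|\mathcal M(w-y_k)\|_{L^p(\nu)}\le C\|f-y_k\|_{L^p(\nu)}.$$
Since $y_k$ is continuous, the upper limit of the averages in the statement is at most $\mathcal M(w-y_k)(x)+C|y_k(x)-f(x)|$. This tends to $0$ in $L^p(\nu)$. ∎

*Proof of Theorem 1.1.* By Lemma 3.2 it suffices to exclude a limit configuration. We may assume $0\in\Sigma$.

Suppose first that $\max_ed_e(x,r)\ge c>0$ for all $x\in\Sigma$ and $r>0$. For small $\varepsilon$, choose at least $c\varepsilon^{1-n}$ points $x_i\in\Sigma\cap B(0,1)$ that are $\varepsilon$-separated. By (4.2) there are molecules $z_i$ at $(x_i,\varepsilon)$ with $|\int z_i\,d\nu|\ge c\varepsilon^{n-1}$.

Keep a fixed proportion of the points, and multiply the molecules by unimodular constants. We may then assume that one component satisfies $\int z_i^\alpha\,d\nu\ge c\varepsilon^{n-1}$ for all $i$. The index $\alpha$ can be taken the same along a sequence $\varepsilon\to0$. By (3.2) and (2.2), the sum $z_\varepsilon=\sum z_i$ satisfies
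$$|z_\varepsilon(X)|\le C\min\Big(\frac{\varepsilon}{\varepsilon+\delta(X)},\,(1+|X|)^{-n}\Big),\qquad\int z_\varepsilon^\alpha\,d\nu\ge c.$$
A subsequence converges weakly in $L^p(\nu)$ to some $f$. The majorant $(1+|X|)^{-n}$ is $\nu$-integrable, so $\int f^\alpha\,d\nu\ge c$. But $z_\varepsilon\to0$ off $\Sigma$, and Lemma 5.1 gives $f=0$. This is a contradiction.

Hence Lemma 4.1 applies. In the new configuration, take $w$ and $z_\varepsilon$ from Lemma 4.2(b). The traces of the $z_\varepsilon$ are bounded in $L^p(\nu')$ because $p>1$, so a subsequence converges weakly. Apply Lemma 5.1 for each $j$. It shows that for $\nu'$-almost every $x\in B(0,1)$ there is a constant $F_0$ with
$$r^{-n}\int_{B(x,r)}|\nabla U-F_0|\to0\qquad\text{as }r\to0.$$
This contradicts Lemma 4.2(a). ∎

## 6. Bounds for the square function by the nontangential maximal function

### 6.1. An estimate in the half-space

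Points of $\mathbb R^n_+$ are written $(t,x)$. The gradient in $x$ is $\nabla'$, and hats denote Fourier transforms in $x$. Hyperbolic distance refers to the metric $|dX|/t$. Let $P_s$ be the Gaussian convolution with symbol $e^{-s^2|\xi|^2}$.

**Proposition 6.1.** *There are $\varepsilon_0,R_0,C$, depending only on $n,m,\lambda,\Lambda$, with the following property. Let $v\in W^{2,2}\cap L^\infty$ have compact support in $\mathbb R^n_+$. Assume that $|A|\le\Lambda$, (2.3) and $t|\nabla A|\le\varepsilon_0$ hold within hyperbolic distance $R_0$ of $\operatorname{supp}v$. Then, with $H=A_{ij}\partial_i\partial_jv$,*
$$\iint t|\nabla v|^2\le C\iint t^3|H|^2+C\|v\|_\infty\iint t\big(|H|+|\nabla A||\nabla v|\big).$$

*Proof.* Put $S^2=\iint t|\nabla v|^2$ and $S_2^2=\iint t^3|\nabla^2v|^2$. Hardy's inequality gives $S\le S_2$. For $J\ge2$, to be chosen, put
$$O^2=\iint J|\xi|e^{-Jt|\xi|}|\hat v|^2\,dt\,d\xi.$$
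Constants $C$ below do not depend on $J$.

*Step 1: an upper bound for $O$.* The coefficient of $\partial_t^2v$ is invertible by (2.3), and every other second derivative contains a derivative in $x$. Hence
$$\partial_t^2v=\operatorname{div}_x\Phi+H_1,\qquad|\Phi|\le C|\nabla v|,\quad|H_1|\le C(|H|+|\nabla A||\nabla v|).$$
Let $\omega=(1-e^{-Jt|\xi|})/(J|\xi|)$. Integrating $\omega\,\partial_t^2|\hat v|^2$ by parts twice gives
$$O^2+2\iint\omega|\partial_t\hat v|^2=-2\operatorname{Re}\iint\omega\,\langle\partial_t^2\hat v,\hat v\rangle.$$
The multiplier $\omega/t=\int_0^1e^{-\tau Jt|\xi|}d\tau$ is a contraction on $L^\infty$. So $H_1$ contributes at most $C\|v\|_\infty\iint t|H_1|$.

The contribution of $\Phi$ is at most
$$CS\Big(\iint\min(t|\xi|,J^{-1})^2\,|\hat v|^2\,\frac{dt}t\,d\xi\Big)^{1/2}.$$
Let $S_\xi^2=\int t(|\partial_t\hat v|^2+|\xi|^2|\hat v|^2)\,dt$. For $t|\xi|\le1$, Cauchy–Schwarz gives $|\hat v|^2\le C(1+\log\frac1{t|\xi|})S_\xi^2$. Also $\int_{t|\xi|>1}|\hat v|^2dt/t\le S_\xi^2$. So the double integral is at most $CJ^{-2}(\log J)^2S^2$, and
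$$O^2\le C\frac{\log J}JS^2+C\|v\|_\infty\iint t\big(|H|+|\nabla A||\nabla v|\big). \tag{6.1}$$

*Step 2: constant coefficients.* Let $A^0$ be constant. Let $y\in W^{1,2}$ have compact support in $\mathbb R^n_+$, and suppose $\operatorname{div}A^0\nabla y=\operatorname{div}F+G$. We claim that
$$\iint\big(t|y|^2+t^3|\nabla y|^2\big)\le CJ^2\iint t|P_{Jt}y|^2+C_J\iint\big(t^3|F|^2+t^5|G|^2\big). \tag{6.2}$$
Testing the equation with $t^3y$ and using Gårding's inequality reduces this to the bound for $\iint t|y|^2$. Take the Fourier transform and scale to $|\xi|=1$. Then
$$\int_0^{1/J}t|\hat y|^2\le C\int t\,|e^{-J^2t^2}\hat y|^2=:I.$$
So some $t_0\in(1/(2J),1/J)$ satisfies $|\hat y(t_0)|^2\le CJ^2I$.

By (2.3), the resulting ordinary differential operator is coercive on $W_0^{1,2}(t_0,\infty)$. It remains coercive after conjugation by $(T+t)^{1/2}$, if $T=T(n,m,\lambda,\Lambda)$ is large. Subtract from $\hat y$ a fixed cutoff function times $\hat y(t_0)$. The energy estimate gives
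$$\int_{t_0}^\infty(T+t)|\hat y|^2\le C|\hat y(t_0)|^2+C\int_{t_0}^\infty(T+t)\big(|\hat F|^2+|\hat G|^2\big).$$
Since $T+t\le C_J\min(t^3,t^5)$ for $t>t_0$, (6.2) follows.

*Step 3: freezing the coefficients.* Take $\alpha\in C_c^\infty(-1,1)$ with $\sum_{l\in\mathbb Z}\alpha(\cdot-l)^2=1$. For small $\kappa$ consider the functions
$$\zeta(t,x)=\alpha(\kappa\log t-l)\prod_{i=1}^{n-1}\alpha\big(\kappa e^{-(l+1)/\kappa}x_i-k_i\big),\qquad l\in\mathbb Z,\ k\in\mathbb Z^{n-1}.$$
They satisfy $\sum\zeta^2=1$ and $t^2\sum|\nabla\zeta|^2\le C\kappa^2$. Each is supported in a box of hyperbolic diameter at most some $R_0=R_0(\kappa)$. If the box meets $\operatorname{supp}v$, then on it $A$ differs from one of its values $A^0$ by at most $\beta_0=C(\kappa)\varepsilon_0$.

Let $y=\partial_jv$ be a derivative in $x$. On the box,
$$\operatorname{div}A^0\nabla y=\partial_jH^0,\qquad H^0=H+(A^0-A)_{il}\partial_i\partial_lv.$$
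So $\zeta y$ solves an equation as in Step 2, with
$$|F|\le C\big(|\zeta||H^0|+|\nabla\zeta||y|\big),\qquad|G|\le C|\nabla\zeta|\big(|H^0|+|\nabla^2v|\big).$$
For fixed $t$, the map $x\mapsto(\zeta(t,x))_\zeta$ is Lipschitz into $\ell^2$ with constant $C\kappa/t$. Hence
$$\sum_\zeta\|P_{Jt}(\zeta y)\|_2^2\le2\|P_{Jt}y\|_2^2+CJ^2\kappa^2\|y\|_2^2.$$
Also $J^2\iint t|P_{Jt}\nabla'v|^2\le CO^2$, and $|\partial_t^2v|\le C(|H|+|\nabla\nabla'v|)$. Summing (6.2) over $\zeta$ and $j$, we obtain
$$S_2^2\le CO^2+C_J\iint t^3|H|^2+C_J(\kappa^2+\beta_0^2)S_2^2.$$
Insert (6.1). Choose $J$ large, then $\kappa$ small, then $\varepsilon_0$ small, and absorb the terms containing $S^2$ and $S_2^2$. ∎

### 6.2. Proof of Theorem 1.2

Outside $\overline\Omega$, set $u=0$ and $\mathcal L=\lambda\Delta$. We use the dyadic cubes $Q$ of $\partial\Omega$, with centers $x_Q$ and side lengths $\ell(Q)$. Put
$$W_Q^J=\{X:|X-x_Q|<J\ell(Q),\ \delta(X)>\ell(Q)/J\}.$$
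For a fixed $J_0$, the set $B(x,r)\cap\Omega$ is covered by the regions $W_Q=W_Q^{J_0}$, where $Q$ ranges over the subcubes of boundedly many cubes $Q_0$ with $\ell(Q_0)\approx r$.

A *tree* is a family of cubes with a top cube, containing every cube between a member and the top. A family is *Carleson* if its members inside any cube $Q$ have total measure at most $C\sigma(Q)$.

The bilateral corona decomposition [HMM1, Lemma 2.2] states the following. Given $\eta$ small and $J'$ large, the cubes split into bad cubes and trees, and the bad cubes and the tops form a Carleson family. Each tree has an $\eta$-Lipschitz graph such that, for every $Q$ in the tree, the points of the graph in $B(x_Q,J'\ell(Q))$ lie within $\eta\ell(Q)$ of $\partial\Omega$, and conversely.

We also declare $Q$ bad if $\delta|\nabla A|$ exceeds $\varepsilon$ on $W_Q^{J_3}$, and we cut the trees accordingly. These cubes form a Carleson family by (1.2), as in Lemma 2.1. The constants are chosen in the order $J_0,J_1,J_2,J_3$, followed by $\eta,J',\varepsilon$.

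Put $m_Q=\sup_{W_Q^{J_2}}(|u|+\delta|\nabla u|)$. We claim that every finite subtree $\mathbf T$ of one of these trees, with top of side $\ell$, satisfies
$$\sum_{Q\in\mathbf T}\int_{W_Q}|\nabla u|^2\delta\le CM^2\ell^{n-1},\qquad M=\max_{Q\in\mathbf T}m_Q. \tag{6.3}$$

Write the graph as $\{t=\phi(x)\}$ and consider the side above it; the other side is treated in the same way. Use the standard map $\rho(t,x)=(t+P_t\phi(x),x)$. It satisfies $|D\rho-I|+t|\nabla^2\rho|\le C\eta$, and $t|\nabla^2\rho|^2\,dt\,dx$ is a Carleson measure. Let $x_Q'$ be the horizontal projection of $x_Q$, and put
$$d(x)=\min_{Q\in\mathbf T}\big(\ell(Q)+|x-x_Q'|\big).$$
For suitable $J_1$, the sets $\rho^{-1}(W_Q)$, $Q\in\mathbf T$, lie in $\{d\le J_1t,\ t\le J_1\ell\}$. Choose $\Psi$ equal to $1$ on this set, supported in $\{d\le4J_1t,\ t\le4J_1\ell\}$, with $t|\nabla\Psi|+t^2|\nabla^2\Psi|\le C$. The difference $\mathcal T$ of the two sets satisfies $\iint_{\mathcal T}dt\,dx/t\le C\ell^{n-1}$.

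For $(t,x)\in\operatorname{supp}\Psi$, passing to ancestors gives $Q\in\mathbf T$ with $\ell(Q)\approx t$ and $|x-x_Q'|\le Ct$. For suitable $J_2$ and $J_3$, the map $\rho$ therefore sends $(t,x)$ into $W_Q^{J_2}$, and its hyperbolic $R_0$-neighborhood into $W_Q^{J_3}$.

By interior regularity, $\tilde u=u\circ\rho$ lies in $W^{2,2}_{\rm loc}$ there. It solves $\tilde A_{ij}\partial_i\partial_j\tilde u=O(\beta|\nabla\tilde u|/t)$, where
$$\tilde A=(D\rho)^{-1}(A\circ\rho)(D\rho)^{-T},\qquad\beta=t(|\nabla A|+|b|)\circ\rho+t|\nabla^2\rho|.$$
We have $t|\nabla\tilde A|\le C\beta$ and $\iint_{\operatorname{supp}\Psi}\beta^2\,dt\,dx/t\le C\ell^{n-1}$.

For small $\eta$ and $\varepsilon$, Proposition 6.1 applies to $v=\Psi\tilde u$ and $\tilde A$, with ellipticity constants $\lambda/2$ and $2\Lambda$. Here
$$|v|+t|\nabla v|\le CM,\qquad|H|\le C\beta|\nabla v|/t+CMt^{-2}1_{\mathcal T}.$$
With $S^2=\iint t|\nabla v|^2$, the proposition and Cauchy–Schwarz give $S^2\le CM^2\ell^{n-1}+CM\ell^{(n-1)/2}S$. This proves (6.3).

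Now fix $Q_0$, and let $M_Q=\max\{m_{Q'}:Q\subset Q'\subset Q_0\}$. By interior estimates, $M_Q\le CN$ on $Q$, where $N=\tilde N_K^{Kr}u$ and $K$ is large. Cut the trees inside $Q_0$ into maximal subtrees on which $\lceil\log_2M_Q\rceil$ is constant. Cubes with $M_Q=0$ contribute nothing. By (6.3), each subtree contributes at most $CM_Q^2\sigma(Q)$, where $Q$ is its top. Each bad cube obeys the same bound trivially.

The bad cubes, the old tops and $Q_0$ form a Carleson family, so together they contribute at most $C\int_{Q_0}N^2d\sigma$. The remaining tops are cubes at which $\lceil\log_2M_Q\rceil$ increases. Those with a given value $j$ are pairwise disjoint, so these tops contribute at most
$$C\sum_j4^j\sigma\big(Q_0\cap\{N\ge c2^j\}\big)\le C\int_{Q_0}N^2d\sigma.$$
Summing over $Q_0$ proves (1.4). ∎

## 7. Square function estimates imply the chord-arc condition

We are in case S. Fix a limit configuration with $0\in\Sigma$, and write
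$$\Delta=\Sigma\cap\overline{B(0,1)},\qquad\|z\|_*^2=\int_{B(0,2)}|\nabla z|^2\delta.$$

**Lemma 7.1.** *Suppose that $\inf_{x,r,e}d_e(x,r)>0$. There are $c_0,C_0>0$ with the following property. For every compact $F\subset\Delta$ with $\nu(F)\ge\nu(\Delta)/2$ and every $\eta\in(0,1)$, there is a potential $y$ such that*

(a) *$|y|\le C_0$ on $\mathbb R^n$;*

(b) *$|y(X)|\le\eta$ if $\operatorname{dist}(X,F)\ge\eta$;*

(c) *$\nu(\Delta\cap\{|y|>\eta\})\le\eta$;*

(d) *$\|y\|_*^2\ge c_0$.*

*Proof.* We construct a potential that oscillates at a small scale $\varepsilon$, and then cancel its values on $\Sigma$ at much smaller scales.

Let $\{x_i\}$ be a maximal $2\varepsilon$-separated subset of $F$. It has at least $c\varepsilon^{1-n}$ points. For a small fixed $\theta$, Ahlfors regularity gives $x_i'\in\Sigma$ with $4\theta\varepsilon<|x_i'-x_i|<\varepsilon/2$. Let $h_i=\varepsilon^{-1}e_1$ on $B(x_i,\theta\varepsilon)$. Using Lemma 3.3, define $h_i$ on $B(x_i',\theta\varepsilon)$ so that all its affine moments vanish and $|h_i|\le C/\varepsilon$. Put $s=\sum E*(h_i\nu)$. By (3.2) and (2.2),
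$$|s|\le\frac{C\varepsilon}{\varepsilon+\operatorname{dist}(\cdot,F)},\qquad|\nabla s|\le\frac C\varepsilon\log\Big(2+\frac\varepsilon\delta\Big).$$

Test $\mathcal L_0s=\sum h_i\nu$ against a bump function that equals $1$ on $B(x_i,\theta\varepsilon)$ and is supported in its double. This gives $\int_{B(x_i,\varepsilon)}|\nabla s|\ge c\varepsilon^{n-1}$. By (2.1) and the gradient bound, half of this lower bound survives on $\{\delta>\tau\varepsilon\}$, for a small fixed $\tau$. Cauchy–Schwarz and summation over $i$ give
$$\int_{B(0,2)\cap\{\delta>\tau\varepsilon\}}|\nabla s|^2\delta\ge2c_0. \tag{7.1}$$

Fix $\varepsilon$ so small that $|s|\le\eta/2$ outside the $\eta/4$-neighborhood of $F$. Multiplying $s$ by a cutoff, we obtain a continuous $f$, supported within $\eta/2$ of $F$, with $|f|\le C$ and $|s-f|\le\eta/2$.

The integrals $\int z\,d\nu$ of the molecules at $(x,r)$ form a compact, convex, balanced subset of $\mathbb C^m$. By (4.2) and the hypothesis, this set contains the ball of radius $cr^{n-1}$ about $0$. So, given a $\rho$-partition $\{x_l,Q_l\}$, there are bounded multiples $z_l$ of molecules at $(x_l,\rho)$ with
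$$\int z_l\,d\nu=f(x_l)\nu(Q_l).$$
We take $z_l=0$ if $f(x_l)=0$. Their sum $q_\rho$ is bounded in $L^2(\nu)$ uniformly in $\rho$, and
$$|q_\rho|\le\frac{C\rho}{\rho+\operatorname{dist}(\cdot,\Sigma\cap\operatorname{supp}f)}.$$

If $g$ is Lipschitz with compact support, (3.2) gives $|\int z_l\,(g-g(x_l))\,d\nu|\le C_g\rho^n\log(1/\rho)$. There are $O(\rho^{1-n})$ nonzero terms, so $q_\rho\to f$ weakly in $L^2(\nu)$ as $\rho\to0$.

By Mazur's lemma, a convex combination $q$ of functions $q_\rho$, with all $\rho$ as small as we please, is as close to $f$ in $L^2(\nu)$ as we please. For such a $q$, the potential $y=s-q$ satisfies (a), (b) and (c). By interior estimates, $\nabla q$ is as small as we please on $\{\delta>\tau\varepsilon\}$. So (d) follows from (7.1). ∎

*Proof of Theorem 1.3.* Theorem 1.2 shows that (i) implies (ii), and (ii) implies (iii). For the converses it suffices, by Lemma 3.2, to exclude a limit configuration.

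Suppose first that $\inf_{x,r,e}d_e(x,r)>0$. Start with $u_0=0$ and $F_0=\Delta$. Given a potential $u_k$ and a compact set $F_k$, let $y_k$ be given by Lemma 7.1 with $F=F_k$ and $\eta=\eta_k\le2^{-k-2}\min(1,\nu(\Delta))$. Set
$$u_{k+1}=u_k+y_k,\qquad F_{k+1}=F_k\cap\{|y_k|\le\eta_k\}.$$
Then $\nu(F_k)\ge\nu(\Delta)/2$, and $|u_k|\le1/2$ on $F_k$, for all $k$.

Since $u_k$ is continuous, we may take $\eta_k$ so small that $|u_k|\le1$ within distance $\eta_k$ of $F_k$. By (a) and (b),
$$\|u_{k+1}\|_\infty\le\max\big(C_0+1,\ \|u_k\|_\infty+\eta_k\big).$$
Hence $\|u_k\|_\infty\le C_0+2$ for all $k$.

As $\eta\to0$, the potentials of Lemma 7.1 are bounded in $\|\cdot\|_*$ by (3.4), and they tend to $0$ locally uniformly off $\Sigma$. So they tend to $0$ weakly for the inner product of $\|\cdot\|_*$. Taking $\eta_k$ smaller if necessary, (d) gives
$$\|u_{k+1}\|_*^2\ge\|u_k\|_*^2+c_0/2.$$
Thus $\|u_k\|_*\to\infty$ while $\|u_k\|_\infty$ stays bounded. This contradicts (3.4).

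Hence Lemma 4.1 applies, since $E=E^T$. In the new configuration, apply (3.4) to the uniformly bounded potentials of Lemma 4.2(b). Fatou's lemma gives
$$\int_{B(0,2)}|\nabla^2U|^2\delta<\infty.$$
By interior estimates, Lemma 2.1 then applies on $B(0,1)$, in the uniform domain $\mathbb R^n\setminus\operatorname{supp}\nu'$, with $F=\nabla U$ and $g=|\nabla^2U|$. It produces boundary balls on which the mean oscillation of $\nabla U$ is arbitrarily small. This contradicts Lemma 4.2(a). ∎

## References

[AGMT] J. Azzam, J. Garnett, M. Mourgoglou, X. Tolsa, *Uniform rectifiability, elliptic measure, square functions, and ε-approximability via an ACF monotonicity formula*, Int. Math. Res. Not. (2023).

[AHMNT] J. Azzam, S. Hofmann, J. M. Martell, K. Nyström, T. Toro, *A new characterization of chord-arc domains*, J. Eur. Math. Soc. 19 (2017).

[DHM] M. Dindoš, S. Hwang, M. Mitrea, *The $L^p$ Dirichlet boundary problem for second order elliptic systems with rough coefficients*, arXiv:1708.02289.

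[DJ] G. David, D. Jerison, *Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals*, Indiana Univ. Math. J. 39 (1990).

[DKPV] B. Dahlberg, C. Kenig, J. Pipher, G. Verchota, *Area integral estimates for higher order elliptic equations and systems*, Ann. Inst. Fourier 47 (1997).

[DM] G. David, S. Mayboroda, *Good elliptic operators on Cantor sets*, Adv. Math. 383 (2021).

[DP] M. Dindoš, J. Pipher, *Regularity theory for solutions to second order elliptic operators with complex coefficients and the $L^p$ Dirichlet problem*, Adv. Math. 341 (2019); arXiv:1612.01568.

[DS] G. David, S. Semmes, *Analysis of and on uniformly rectifiable sets*, Amer. Math. Soc., 1993.

[GMT] J. Garnett, M. Mourgoglou, X. Tolsa, *Uniform rectifiability from Carleson measure estimates and ε-approximability of bounded harmonic functions*, Duke Math. J. 167 (2018).

[HLMN] S. Hofmann, P. Le, J. M. Martell, K. Nyström, *The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability*, Anal. PDE 10 (2017).

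[HMM1] S. Hofmann, J. M. Martell, S. Mayboroda, *Uniform rectifiability, Carleson measure estimates, and approximation of harmonic functions*, Duke Math. J. 165 (2016).

[HMM2] S. Hofmann, J. M. Martell, S. Mayboroda, *Transference of scale-invariant estimates from Lipschitz to nontangentially accessible to uniformly rectifiable domains*, Anal. PDE 17 (2024).

[HMMTZ] S. Hofmann, J. M. Martell, S. Mayboroda, T. Toro, Z. Zhao, *Uniform rectifiability and elliptic operators satisfying a Carleson measure condition*, Geom. Funct. Anal. 31 (2021).

[HMT] S. Hofmann, J. M. Martell, T. Toro, *$A_\infty$ implies NTA for a class of variable coefficient elliptic operators*, J. Differential Equations 263 (2017).

[HMU] S. Hofmann, J. M. Martell, I. Uriarte-Tuero, *Uniform rectifiability and harmonic measure, II: Poisson kernels in $L^p$ imply uniform rectifiability*, Duke Math. J. 163 (2014).

[JN] B. Jaye, F. Nazarov, *Reflectionless measures for Calderón–Zygmund operators I: general theory*, J. Anal. Math. 135 (2018).

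[KKPT] C. Kenig, H. Koch, J. Pipher, T. Toro, *A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations*, Adv. Math. 153 (2000).

[KP] C. Kenig, J. Pipher, *The Dirichlet problem for elliptic equations with drift terms*, Publ. Mat. 45 (2001).

[L] J. Lewis, *Uniformly fat sets*, Trans. Amer. Math. Soc. 308 (1988).

[M] D. Mitrea, *Distributions, partial differential equations, and harmonic analysis*, 2nd ed., Springer, 2018.

[V] A. G. Vitushkin, *The analytic capacity of sets in problems of approximation theory*, Russian Math. Surveys 22 (1967).
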